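\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\qedsymbol}{Q.E.D.}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Closed CMC surfaces]{Closed constant mean curvature surfaces in homogeneous three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any homogeneous three-manifold diffeomorphic to $\R^3$. We show that $X$ contains closed immersed surfaces of constant mean curvature $H>0$ and arbitrarily large genus, none of them multiply covered, exactly when $2H$ exceeds the Cheeger constant of $X$. No rotational symmetry is required. In particular, every $H>0$ occurs in $\mathrm{Sol}_3$. The surfaces come from minimizing a reduced energy over rings of touching spheres that narrowly fail to close.
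\end{abstract}
\maketitle

\section{Introduction}

An $H$-surface in a Riemannian three-manifold is an immersed surface of constant mean curvature $H>0$. Equivalently, it is a critical point of
\begin{equation}\label{action}
\mathcal A=\mathrm{Area}-2H\,\mathrm{Vol}.
\end{equation}
In $\R^3$, Hopf proved that $H$-spheres are round and asked whether there are other closed $H$-surfaces. Wente \cite{We} found tori, and Kapouleas \cite{Ka1,Ka2} found examples of every higher genus. For tori in the other space forms, see \cite{Bo}. In homogeneous three-manifolds the spheres are now classified, and the present paper treats the remaining half of Hopf's problem.

Let $X$ be a homogeneous three-manifold diffeomorphic to $\R^3$, with Cheeger constant $\Ch(X)$. It is isometric to a Lie group $G$ with a left invariant metric, and $G$ has no nontrivial compact subgroup. We identify tangent vectors with elements of the Lie algebra $\g$ by left translation. After work of Abresch and Rosenberg \cite{AR}, Daniel and Mira \cite{DM} and Meeks \cite{Me}, the following was proved by Meeks, Mira, P\'erez and Ros \cite[Theorems 1.1, 1.2 and Section 3.1]{MMPR1}.

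\smallskip
\noindent(S) \emph{For every $H>\Ch(X)/2$ there is an $H$-sphere $S$ in $X$, and every $H$-sphere is a left translate $pS$. The Jacobi operator of $S$ has index one and nullity three. The unit normal of $S$, viewed as a map to the unit sphere $\mathbb S^2\subset\g$, is a diffeomorphism.}
\smallskip

Much less is known in positive genus. Fern\'andez and Mira \cite[Section 4.5]{FM} list the construction of such closed surfaces as an open problem even for the spaces with a four-dimensional isometry group. Our main concern is the generic case, where this group has dimension three. It includes the Thurston geometry $\mathrm{Sol}_3$, the nonflat metrics on $\widetilde{\mathrm E}(2)$, and most metrics on $\widetilde{\mathrm{SL}}(2,\R)$ and on the nonunimodular groups. In this case $S$ is not explicit, and we know of no closed example of positive genus in the literature. Gluing constructions in general manifolds \cite{BM,Bu} use small, nearly round spheres, so they need large $H$. They also assume a balanced and nondegenerate network to start from.

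We will prove that \emph{for every such $X$ and every $H>\Ch(X)/2$ there are closed connected $H$-surfaces in $X$ of arbitrarily large genus which cover no other $H$-surface}. The range of $H$ is sharp. Moreover, one such surface can be made to contain approximate copies of any finite collection of $H$-spheres. See Theorem \ref{main} and Corollary \ref{genus}.

The only information about $S$ that we use is (S). We do not solve the balancing equations. Instead, a symmetry theorem and a rigidity theorem provide rigid clusters of touching spheres. A neck theorem and a reduction theorem show that, once catenoidal necks are inserted, \eqref{action} behaves like an elastic energy of the gaps between the spheres, uniformly in their number. We then join rigid clusters into a long ring which almost closes but cannot close exactly. The energy has a small positive local minimum, and this is the desired surface.

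Joining spheres by necks under tension and compression is the idea of Kapouleas \cite{Ka1}. We match Cauchy data as in \cite{MPP}, and use a variational reduction as in \cite{PX}. The discrete part is modelled on rigid unit distance graphs \cite{Ma}, and on chains of regular tetrahedra, which never close \cite{Sw} but can nearly do so \cite{EW}.

We remark that our surfaces are immersed, and that the method gives a lower bound for the genus without prescribing it. From now on $X$ and $H>\Ch(X)/2$ are fixed.

\section{Symmetry theorem}

We regard $G$ as the space of $H$-spheres. In this section we show that the infinitesimal symmetries of the relation ``$pS$ touches $qS$'' preserve a Riemannian metric.

Orient $S$ by the normal opposite to its mean curvature vector. Let $\sigma(\nu)\in G$ be the point of $S$ with normal $\nu\in\mathbb S^2$. The map $\sigma$ is real analytic. Define $\xi_\nu\in\g^*$ by
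\[
\xi_\nu(Y)=\langle\nu,\mathrm{Ad}_{\sigma(\nu)}^{-1}Y\rangle .
\]
This is the normal component on $S$ of the right invariant Killing field determined by $Y$. For $Y\ne0$ it is a nonzero Jacobi function, since $\exp(\R Y)$ preserves no nonempty compact set. Zero is the second eigenvalue on $S$, so by Cheng's theorem \cite{Ch} this function has no critical zero. Thus $\xi_\nu$ and its two first derivatives are independent, and $\nu\mapsto\R_+\xi_\nu$ is a diffeomorphism onto the sphere of rays in $\g^*$.

Let $(p,\nu)$ denote the unit vector $\nu$ at the point $p\sigma(\nu)$. In these coordinates the contact form of the unit tangent bundle of $X$ is $\theta=\xi_\nu(p^{-1}dp)$. This identifies that bundle, as a contact manifold, with the bundle $S^*G$ of cotangent rays. Reversal of unit vectors becomes
\[
\iota(p,\nu)=(p\,c(\nu),-\nu),\qquad c(\nu)=\sigma(\nu)\sigma(-\nu)^{-1},
\]
and $\iota^*\theta=-\theta$. The spheres $pS$ and $p\,c(\nu)S$ touch at $p\sigma(\nu)$ with opposite normals. Put
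\[
W=\{\nu:\ c\text{ is an immersion at }\nu,\ c(\nu)\neq1\}.
\]
Since $c(-\nu)=c(\nu)^{-1}$, we have $W=-W$.

In the chart
\begin{equation}\label{chart}
\nu^\perp\times\R\ni(x,z)\mapsto\sigma(\nu)\exp(z\nu)\exp(x)
\end{equation}
the metric is independent of $z$ and is Euclidean at the origin. Near the origin, $S$ and $c(\nu)S$ are graphs $z=f^-(x)$ and $z=f^+(x)$, with mean curvature vectors pointing down and up respectively. The Hessian of $f^+-f^-$ at $0$ has trace $4H$. It is nondegenerate exactly when $dc(\nu)$ is injective, because both kernels describe the common tangent directions of the Legendrian lifts of the two graphs.

For $\nu\in W$ and small $d$, the equation
\begin{equation}\label{gap}
q=p\,\sigma(\nu)\exp(d\,\nu)\,\sigma(-\nu)^{-1}
\end{equation}
defines local coordinates $(p,\nu,d)$ for pairs $(p,q)$. We call $d$ the \emph{gap}. In the chart translated by $p$, the sphere $qS$ is the graph of $f^++d$. Differentiating \eqref{gap} at $d=0$ gives
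\begin{equation}\label{dgap}
\dot d=-\xi_\nu(\dot p)-\xi_{-\nu}(\dot q).
\end{equation}
In particular $(\nu,\nu')\mapsto c(\nu)c(\nu')$ is a submersion at the points of $W\times W$ where $\xi_{-\nu}$ and $\xi_{\nu'}$ are independent.

A \emph{motion} is a continuous vector field $K:G\to\g$ such that
\begin{equation}\label{motion}
\xi_\nu(K(p))+\xi_{-\nu}(K(p\,c(\nu)))=0\qquad(p\in G,\ \nu\in W).
\end{equation}
Let $\mathcal M$ be the space of motions.

\begin{thm}[Symmetry theorem]\label{sym}
There are a left invariant metric $g_*$ on $G$ and a closed connected group $\G$ of isometries of $g_*$ whose Lie algebra is $\mathcal M$. The group $\G$ contains the left translations, its action on $S^*G$ commutes with $\iota$, and it is not nilpotent.
\end{thm}

The proof uses a curvature invariant. Let $\xi\in\R_+\xi_\nu$ with $\nu\in W$. The spheres near $S$ that touch $c(\nu)S$ near $\sigma(\nu)$ form a surface through $1\in G$, tangent to $\ker\xi$. Choose a defining function $F_\xi$ of it with $dF_\xi(1)=\xi$. When $F_{-\xi}$ is also defined, set
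\[
\beta_\xi=\mathrm{Hess}_1(F_\xi+F_{-\xi})|_{\ker\xi}.
\]
This quadratic form does not depend on the choices. It is even in $\xi$ and positively homogeneous of degree one.

\begin{lem}\label{beta}
The set $W$ is open and dense, and $\beta\not\equiv0$. The stabilizer of $\beta$ in $\mathrm{GL}(\g)$ has compact identity component.
\end{lem}

\begin{proof}[Proof of Lemma \ref{beta}]
The set $\Delta=\{q:qS\cap S\neq\emptyset\}$ is compact and has interior points, so $\partial\Delta$ has positive area. For $q\in\partial\Delta$ the two spheres are tangent. If $q\ne1$, their normals are opposite by (S), so $q\in c(\mathbb S^2)$. By the area formula we can fix $q\in\partial\Delta\setminus\{1\}$ with $c^{-1}(q)\subset W$. Hence $W$ is nonempty, and it is dense by analyticity.

Let $\Lambda_p$ be the fibres of $S^*G$, and let $j$ be the fibrewise antipodal map. The surfaces $\iota\Lambda_p$ foliate $S^*G$, and $\{F_\xi=0\}$ is locally the projection of the leaf through $(1,\R_+\xi)$. Suppose that $\beta\equiv0$. Then $j$ preserves the tangent planes of this foliation, so $j\iota\Lambda_1=\iota\Lambda_z$ for some $z$. Projecting gives $z\,c(\mathbb S^2)=c(\mathbb S^2)$. Thus $z$ lies in a compact subgroup, and $z=1$.

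It follows that $S$ and $qS$ have two tangencies whose gaps, as functions of $q$, vanish on the same surface and have opposite signs. So near $q$ one of the gaps is always nonpositive. A small nonpositive gap forces an intersection, since the Hessian of $f^+-f^-$ has a positive eigenvalue. Then $q$ is interior to $\Delta$, a contradiction.

Fix a volume form on $\g$ and put $f(\xi)(\eta)=\beta_\xi(\xi\times\eta)$. Then $f$ is nonzero, even, and positively homogeneous of degree three. It is meromorphic on $\g^*\setminus\{0\}$, that is, locally a quotient of real analytic functions. Indeed, the Hessians are obtained by inverting the projections to $\ker\xi$ of planes that depend analytically on $\xi$. If $A$ preserves $\beta$, then $f(A^*\xi)=Rf(\xi)$ for an invertible linear map $R$.

We claim that $A=I$ if its eigenvalues are real and positive. For scalar $A$ this follows from the degree of $\beta$. Otherwise $A^*$ is nonscalar on some invariant plane $\Pi$. Divide $f$ by the integer power of a linear form defining $\Pi$ for which the restriction $f_0$ to $\Pi\setminus\{0\}$ is defined and nonzero. Then $f_0$ is meromorphic, equivariant in the same sense, and positively homogeneous of some degree $n\in\mathbb Z$, with
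\begin{equation}\label{parity}
f_0(-\xi)=-(-1)^nf_0(\xi).
\end{equation}

If $A^*|_\Pi$ is diagonal, then $F(y)=f_0(1,y)$ satisfies $F(\mu y)=R'F(y)$ with $0<\mu\neq1$. The nonzero Laurent coefficients of $F$ at $0$ are eigenvectors of $R'$ with distinct eigenvalues. So $F$ is a Laurent polynomial.

If $A^*|_\Pi$ is a Jordan block, then in suitable coordinates $F(y)=f_0(y,1)$ satisfies $TF=R'F$, where $TF(y)=F(y+1)$. Hence $P(T)(T-1)^iF=0$ for some $i$ and some polynomial $P$ with $P(1)\neq0$. For large $y$, $F$ is a Laurent series in $1/y$. On such series $P(T)$ is injective, and $T-1$ is injective on those having only negative powers of $y$. So $F$ is a polynomial.

In both cases $f_0$ is rational on an open set, and hence on the connected set $\Pi\setminus\{0\}$. This contradicts \eqref{parity} and proves the claim.

Finally, let $Y$ belong to the Lie algebra of the stabilizer. It has at most one pair of nonreal eigenvalues, so $e^{tY}$ has positive eigenvalues for some $t>0$. Then $e^{tY}=I$. A connected Lie group whose one-parameter subgroups are all periodic is compact, by the Cartan--Iwasawa--Malcev theorem.
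\end{proof}

\begin{proof}[Proof of Theorem \ref{sym}]
First, motions are smooth. Choose open sets $W_1,W_2\subset W$ such that $c(\nu)c(\nu')$ is a submersion on $W_1\times W_2$. The $\xi_\nu$ with $\nu\in W_i$ span $\g^*$. So there is $b_i\in C_c^\infty(W_i,\g)$ with $\int\xi_\nu(Y)b_i(\nu)\,d\nu=Y$ for all $Y$. By \eqref{motion},
\[
K(p)=-\int\xi_{-\nu}\bigl(K(p\,c(\nu))\bigr)\,b_i(\nu)\,d\nu .
\]
Using this for $i=1$ and then for $i=2$, we write $K$ as its own convolution with a smooth compactly supported kernel.

Next, the lift of $K$ to $S^*G$ is the contact field with Hamiltonian $\xi_\nu(K(p))$. As $W$ is dense, \eqref{motion} says exactly that this field is invariant under $\iota$. The local flow of a motion therefore permutes the leaves $\iota\Lambda_p$. Its differentials lie in the compact group of Lemma \ref{beta}. An inner product on $\g$ invariant under that group gives a metric $g_*$ for which all motions are Killing fields. Let $\G$ be the identity component of the group of isometries of $g_*$ whose lifts commute with $\iota$.

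It remains to see that $\G$ is not nilpotent. This is clear unless $G$ is abelian or the Heisenberg group. In those two cases $X$ has a circle of isometric automorphisms. By (S) it acts on the space of $H$-spheres, commuting with $\iota$. Its generator has nonzero eigenvalues in its adjoint action on the generators of left translations. So $\mathcal M$ is not nilpotent.
\end{proof}

\section{Rigidity theorem}

Consider a finite graph without loops. A \emph{configuration} assigns $p_v\in G$ to each vertex. To each oriented edge $e$ from $v$ to $w$ it assigns a direction $\nu_e\in W$ and a small gap $d_e$ satisfying \eqref{gap} with $(p,q)=(p_v,p_w)$. The reversed edge has data $(-\nu_e,d_e)$. The $p_v$ are local coordinates on the space of configurations.

A configuration with all $d_e=0$ is a \emph{framework}. The group $\G$ acts on frameworks. We call a framework
\begin{itemize}
\item \emph{separated} if the directions at each vertex are distinct;
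\item \emph{independent} if the differentials of the $d_e$ are linearly independent;
\item \emph{rigid} if every vector in their common kernel is the restriction of a motion.
\end{itemize}
A \emph{tripod} at $q$ consists of three directions $\nu_i\in W$ with independent covectors $\xi_{\nu_i}$. By \eqref{dgap}, $q$ is then locally a smooth function of its \emph{feet} $q\,c(\nu_i)$. Attaching a new vertex by a tripod preserves rigidity and independence.

\begin{thm}[Rigidity theorem]\label{rigid}
There is a compact set $Z\subset G$ with the following property. Given tripods at finitely many distinct points of $G\setminus Z$, there is a connected, separated, independent, rigid framework $B$ with distinct trivalent vertices whose positions and directions approximate these tripods as closely as we wish. Moreover, only the identity of $\G$ fixes all vertices of $B$.
\end{thm}

For the proof we need to generate many spheres from finitely many. A \emph{seed} is a tuple $u\in G^{n_0}$. A map from an open set of seeds to $G$ is \emph{constructible} if it is obtained from the entries of $u$ by finitely many tripod steps. Coincidences among the intermediate points are allowed.

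\begin{lem}\label{dense}
There are a nonempty open set $\mathcal U$ of seeds and a compact set $Z_0\subset G$ with the following property. For $u_0\in\mathcal U$ and $q\in G$ there is a family of constructible maps, defined on one neighbourhood of $u_0$ and bounded in $C^2$, whose values at $u_0$ are dense near $q$. If $A$ is a finite set disjoint from $Z_0\cup\{q\}$, the constructions at $u_0$ can be chosen to avoid a fixed neighbourhood of $A$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{dense}]
Requiring a sphere to touch two given spheres, with independent covectors, confines it to a curve in $G$. We call this curve a rail. The directions of the rails through a point are dense.

Choose $\nu,\nu'\in W$ with $\xi_{-\nu},\xi_{\nu'}$ independent. Consider the closed chain of touching spheres
\[
q_0=1,\quad q_1=c(\nu),\quad q_2=c(\nu)c(\nu'),\quad q_3=q_1,\quad q_4=q_0 .
\]
For $0\le i\le3$ choose a rail through $q_i$ with a generic direction $Y_i$. Going around the chain by four tripod steps defines a map $\Phi_0$ of the first rail to itself, fixing $q_0$. By \eqref{dgap} its derivative there is
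\[
\frac{\xi_{\nu'}(Y_1)}{\xi_{-\nu}(Y_1)}\cdot\frac{\xi_{-\nu}(Y_3)}{\xi_{\nu'}(Y_3)} .
\]
We choose $Y_1,Y_3$ so that this lies in $(2/3,5/6)$.

Translate the rail at $q_3$ slightly, so that it passes through a point whose gap is zero with $q_2$ and nonzero with $q_0$. This gives a second contraction $\Phi_1$, with a different, nearby fixed point. The arc $I$ between the two fixed points satisfies $I=\Phi_0(I)\cup\Phi_1(I)$. Hence the images of any nearby starting point under compositions of $\Phi_0,\Phi_1$ accumulate at every point of $I$.

One more given sphere determines a starting point on the rail. Take all the given spheres as a seed. The construction persists for nearby seeds and stays in a compact set. Compositions of uniform contractions have uniformly bounded first and second derivatives with respect to parameters, by the chain rule and summation of a geometric series.

Now take three left translates of this device, placed at the feet $c(\mu_i)$ of a tripod at $1$ with $\xi_{-\mu_i}(Y_0)\neq0$. Their union is our seed. The tripod maps the product of the three arcs onto a set with interior. This defines $\mathcal U$ and $Z_0$, and proves the assertion for $q$ in a nonempty open set $U_0=U_0(u_0)$.

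The set $c(W)$ is symmetric and $c(W)^2$ has interior, so the open sets $U_n=U_0\,c(W)^n$ cover $G$. A point of $U_{n+1}$ has a tripod with feet in $U_n\setminus A$. The tripod map is a submersion, so the lemma follows by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Consider independent frameworks made of a seed in $\mathcal U$, finitely many vertices attached successively by tripods, and some extra edges. The nearby frameworks on the same graph are parametrized by a submanifold $V\subset\mathcal U$, whose codimension is the number of extra edges. Choose such a framework $F$ with $\dim V$ minimal. Let $u_0$ be its seed and fix $\dot u\in T_{u_0}V$.

Call $f$ a limit map if it is a $C^1$ limit of constructible maps on a neighbourhood of $u_0$. Suppose that two limit maps satisfy $f'(u_0)=f(u_0)c(\nu)$ with $\nu\in W$. Then their gap has zero derivative along $\dot u$. For otherwise the gap of two close constructible approximations would have a regular zero on $V$ near $u_0$. Adding their constructions and one extra edge would lower $\dim V$.

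By Lemma \ref{dense}, every $q\in G$ equals $f(u_0)$ for some limit map $f$. Put $K(q)=df(\dot u)$. Applying the preceding paragraph to the feet of a tripod at $q$ shows that $K(q)$ does not depend on $f$. The $C^2$ bounds and this uniqueness imply that $K$ is continuous, and \eqref{motion} holds. Thus $K$ is a motion. Every vertex of $F$ is constructible, so $F$ is rigid.

Identify the vertices of $F$ that have the same position. Then delete edges until the remaining differentials are a basis of their span. Both operations preserve rigidity. Let $Z$ be the union of $Z_0$ and the resulting vertex set.

Let $A$ be the set of prescribed positions. After perturbing the prescribed directions, we may assume that no foot lies in $A$. Approximate the feet by constructions at $u_0$ that avoid a neighbourhood of $A$. Do the same for four nearby points in general position, chosen so that an isometry of $g_*$ fixing them is the identity. Attach all points of these constructions in order, reusing a vertex whenever its position is already present. Finally attach the required trivalent vertices, whose positions are new.

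The result $B$ is rigid and independent, and its vertices have distinct positions. Two edges at a vertex with the same direction would have the same endpoint, contrary to independence. So $B$ is separated. If $B$ were disconnected, we could translate one component towards a vertex of another, keeping the rest fixed. No Killing field of $g_*$ does this. So $B$ is connected.
\end{proof}

\section{Neck theorem}

We now replace two nearly touching discs by an annulus. The neck size must be allowed to pass through zero.

Fix a compact set $W_0\subset W$. For $\nu\in W_0$ we work in the chart \eqref{chart}, over a small disc $|x|\le\rho$. Derivatives in $\nu$ refer to local orthonormal frames of $\nu^\perp$. The equation for $H$-graphs does not contain $z$. So for small $\psi=(\psi^+,\psi^-)$ in $C^{2,1/2}(\{|x|=\rho\})$ there are solutions $f^\pm_\psi$ near $f^\pm$ with boundary values $f^\pm+\psi^\pm$. The function $f_\psi^+-f_\psi^-$ has a nondegenerate critical point $a_\psi$ near $0$. Its critical value $D=D(\nu,\psi)$ is a smooth function, and adding a constant to $\psi^+$ adds that constant to $D$.

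Recall the flux of a Killing field through a closed curve on an $H$-surface \cite{KKS}. It is the integral of the conormal component along the curve, corrected by $2H$ times the flow through a spanning chain. Since $X$ is contractible, it depends only on the homology class of the curve. We write
\[
\Psi(d)=d^2/\bigl|\log|d|\bigr|,\qquad\Psi(0)=0 .
\]

\begin{thm}[Neck theorem]\label{neck}
Fix a sufficiently small $\rho$. For $\nu\in W_0$ and small $\psi$ with $D\neq0$, the two boundary curves span an $H$-annulus. It depends smoothly on $(\nu,\psi)$, and so does a number $\tau$, its signed neck size. Uniformly as $\|\psi\|\to0$, the following hold.
\begin{enumerate}
\item[(a)] $\tau=(1+o(1))\,D/(2|\log|D||)$.
\item[(b)] Over $\rho/2\le|x|\le\rho$ the annulus consists of the graphs of $f_\psi^\pm+w^\pm$. In $C^{2,1/2}$ we have $\|w^\pm\|\le C|\tau|$ and $\|\partial_{(\nu,\psi)}w^\pm\|\le C/|\log|D||$.
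\item[(c)] The flux through the waist, towards the $+$ end, of the right invariant fields is $2\pi\tau(\xi_\nu+o(1))\in\g^*$.
\item[(d)] Let $\mathcal B$ be the value of $\mathcal A$ on the annulus minus its value on the two discs. Then $C^{-1}\Psi(D)\le\mathcal B\le C\Psi(D)$.
\end{enumerate}
Extended by zero to $\{D=0\}$, the functions $\tau,w^\pm,\mathcal B$ are of class $C^1$.
\end{thm}

We begin with the linear problem. Let $\tau\ne0$ be small, $t=|\tau|$, $r=t\cosh s$ and $t\cosh\ell=\rho$. We work on the cylinder of points $(s,\omega)\in[-\ell,\ell]\times\mathbb S^1$, with the norms $\|r^{-1/2}v\|_{C^{j,1/2}}$. The Jacobi operator of the catenoid is a multiple of
\[
L=\partial_s^2+\partial_\omega^2+2\sech^2s .
\]
Fix a smooth odd function $\chi$ with $\chi(s)=1$ for $s\ge1$, and put
\[
k=(\partial_s^2-1+2\sech^2s)(\chi\sinh s).
\]
Then $k=O(\sech s)$, and integration by parts gives $\int_\R k\sech s\,ds=4$. Let $\mathcal X$ consist of the $v\in C^{2,1/2}$ which are constant on each boundary circle and whose Fourier coefficients satisfy $v_0(0)=v_0'(0)=v_{\pm1}(0)=0$.

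\begin{lem}\label{lin}
The map $(v,b)\mapsto Lv+t^{1/2}k\,b\cdot\omega$ is an isomorphism from $\mathcal X\times\R^2$ to $C^{0,1/2}$. Its inverse is bounded uniformly for large $\ell$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lin}]
After division by $t^{1/2}$ the weight is comparable to $e^{|s|/2}$. In mode $0$ we solve the initial value problem using $\tanh s$ and $1-s\tanh s$. Its kernel is $O(1+|s-s'|)$ for $s'$ between $0$ and $s$, which gives the weighted bound.

For the sum of the modes $|n|\geq2$ the Dirichlet problem is coercive. The function $\phi(s)=\|v(s,\cdot)\|_{L^2}$ satisfies $\phi''\ge2\phi-\|Lv(s,\cdot)\|_{L^2}$ where it is positive. So a multiple of $\cosh(s/2)$ is a barrier.

In the modes $\pm1$ the homogeneous solutions are $\sech s$ and $\sinh s+s\sech s$. The Dirichlet problems on $[-\ell,0]$ and $[0,\ell]$ therefore have Green functions that are $O(e^{-|s-s'|})$. The two solutions match to first order at $0$ exactly when the right hand side is orthogonal to $j_\ell$, the piecewise solution with $j_\ell(0)=1$ and $j_\ell(\pm\ell)=0$. We have $0\le j_\ell\le\sech s$ and $\int kj_\ell\to4$. This determines $b$, with a uniform bound. Local elliptic estimates finish the proof.
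\end{proof}

\begin{proof}[Proof of Theorem \ref{neck}]
At first we treat $\tau$ as a free parameter. Let $(v,b)$ lie in the unit ball of $\mathcal X\times\R^2$, and put
\[
m=\tfrac12(f^+_\psi+f^-_\psi),\qquad h=\tfrac12(f^+_\psi-f^-_\psi),\qquad a=a_\psi+t^{1/2}b .
\]
Let $M$ be the linear isometry, closest to the identity, from Euclidean space to the metric frozen at $a$ which takes the horizontal plane to the tangent plane of the graph of $m$. If $M'$ is its horizontal part, then its vertical part has the form $\nabla m(a)\cdot M'(y,\zeta)+\kappa\zeta$, with $\kappa$ near $1$.

Along the unit catenoid fix a smooth rotationally symmetric field $n$ whose component along the unit normal $(-\omega\sech s,\tanh s)$ is $1$, and which equals $(0,\coth s)$ for $|s|\geq1$. Let $\vartheta(r)$ be a cut-off, equal to $1$ for $r\le\rho/8$ and to $0$ for $r\geq\rho/4$. Define an immersed annulus by
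\begin{equation}\label{ansatz}
\begin{split}
(y/t,\ \zeta/\tau)&=(\omega\cosh s,\ s)+v\,n,\\
x&=y+\vartheta(r)\bigl(a+M'(y,\zeta)-y\bigr),\\
z&=m(x)-m(a)+\chi(s)\bigl(h(x)-h(a)\bigr)+\kappa\zeta .
\end{split}
\end{equation}
Let $\mathcal H$ be the trace of its second fundamental form for the normal pointing up on the end $s>0$. Set $\mathcal F=r^2(\mathcal H-2H)/\tau$. We claim that
\begin{equation}\label{expand}
\mathcal F=Lv+\sgn(\tau)\,t^{1/2}k\,\bigl(\nabla^2h(a_\psi)b\bigr)\cdot\omega+\mathcal Q,
\end{equation}
where $\mathcal Q$ and its derivative in $(v,b)$ have norm at most $C\rho^{1/2}+o(1)$. Here $C$ is independent of $\rho$, and $o(1)\to0$ as $t+\|\psi\|\to0$ with $\rho$ fixed.

To see this, first consider a unit strip around $s_0$ in the region $\vartheta=1$. Put $r_0=r(s_0)$ and $P=\nabla h(a)$. There
\[
(x-a,z)=M(y,\zeta)+\bigl(0,\ \chi\,P\cdot(x-a)+O(r^2)\bigr).
\]
Dilate by $1/r_0$. Then $r_0(\mathcal H-2H)$ is a smooth function of $r_0$, of $P$ and of the $2$-jet of $(y,\zeta)/r_0$, with uniformly bounded derivatives.

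We must divide this function by $t/r_0$. For bounded $s_0$ that is harmless. For large $|s_0|$ the jet differs from that of a horizontal plane by $t/r_0$ times a bounded affine function of the jet of $v$. The expression vanishes on horizontal planes, because \eqref{ansatz} maps them to vertical translates of the graph of $f^\pm_\psi$. By the integral form of Taylor's formula, $\mathcal F$ is therefore a smooth function of $r_0$, $P$ and the $2$-jet of $v$, with bounds independent of $s_0$ and $t$.

At $r_0=P=0$ it is the normalized Euclidean mean curvature of the perturbed catenoid, with linear part $Lv$. For $M=I$, the term containing $P$ has normal component $\sgn(\tau)\chi\sinh s\,P\cdot\omega$ on the scale of the unit catenoid. Since $M=I+o(1)$, we obtain
\[
\mathcal F=Lv+\sgn(\tau)\,k\,P\cdot\omega+O\bigl(r_0+\|v\|^2_{C^{2,1/2}(\text{strip})}+|P|^2\bigr)+o(1)|P| ,
\]
together with the differentiated estimate. Now $v=O(r^{1/2})$, $t\le r$ and $P=t^{1/2}\nabla^2h(a_\psi)b+O(t)$. This gives the claim where $\vartheta=1$.

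When $\psi=0$ and $a=0$ the cut-off has no effect, so the same computation applies up to the boundary. For $r\ge\rho/8$, $\mathcal F$ is a difference quotient, with step $\tau$, of the graph operator at the exact solution $f^\pm_\psi$. It thus differs by $o(1)$, in $C^1$, from its value at $\psi=0$, $a=0$. No derivative of $\psi$ is lost, because $x=r\omega$ near the boundary. This proves \eqref{expand}.

Choose $\rho$ small, and then $t$ and $\psi$ small. By Lemma \ref{lin} and the contraction principle, $\mathcal F=0$ has a unique solution $(v,b)$ in the unit ball, and it lies in the interior. Identify the cylinders for nearby values of $t$ by keeping $s$ fixed where $r\le\rho/16$ and $r$ fixed where $r\ge\rho/8$. The description of $\mathcal F$ above shows that its derivatives in $\nu,\psi$ and $\log t$ are bounded. By the implicit function theorem the same holds for $(v,b)$.

On the boundary circles,
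\[
z=f_\psi^\pm(x)-f^\pm_\psi(a)\pm\kappa\tau\bigl(\ell+v(\pm\ell)\coth\ell\bigr).
\]
So a vertical translate of the annulus has the required boundary precisely when
\[
2h(a)=\kappa\tau\bigl(2\ell+(v(\ell)+v(-\ell))\coth\ell\bigr).
\]
Since $a_\psi$ is a critical point, $2h(a)=D+O(t)$. The condition becomes
\begin{equation}\label{match}
D=\tau\bigl(2\kappa_0\log(1/t)+\Theta\bigr).
\end{equation}
Here $\kappa_0=1+o(1)$ is the value of $\kappa$ at $a_\psi$, and $\Theta$ is bounded together with its derivatives in $\nu,\psi,\log t$. The $\tau$-derivative of the right hand side is $2\kappa_0\log(1/t)+O(1)$. Hence \eqref{match} has a unique small solution. It satisfies (a), and $|\partial_{(\nu,\psi)}\tau|\le C/|\log|D||$.

The functions $w^\pm/\tau$ are bounded with their derivatives in $\nu,\psi,\log t$, and (b) follows. The waist $s=0$ has length $2\pi t(1+o(1))$ and conormal $\sgn(\tau)\partial_z+o(1)$. It spans a disc of area $O(t^2)$. This proves (c).

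Finally, $\mathcal B\to0$ as $D\to0$. The annulus and the discs are $H$-surfaces with the same boundary. So the variation of $\mathcal B$ is the boundary integral of the velocity against the difference of the conormals. It is $O(|\tau|)$ by (b), and thus $\mathcal B$ is $C^1$. When a constant is added to $\psi^+$, the variation is the flux of $\partial_z$, namely $2\pi\tau(1+o(1))$. Integrating from $D=0$ and using (a), we get (d).
\end{proof}

\section{Reduction theorem}

Fix a compact set $W_0=-W_0\subset W$ and a number $\epsilon_0>0$. A configuration on a graph without isolated vertices is \emph{$\delta$-admissible} if all directions lie in the interior of $W_0$, the directions at each vertex are more than $\epsilon_0$ apart, and all $|d_e|<\delta$. The valences are then bounded.

\begin{thm}[Reduction theorem]\label{red}
There are $\delta,C>0$, independent of the graph, and a left invariant $C^1$ function $\E$ on the $\delta$-admissible configurations such that
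\begin{equation}\label{comp}
C^{-1}\sum_e\Psi(d_e)\le\E\le C\sum_e\Psi(d_e).
\end{equation}
Each critical point of $\E$ gives a closed, possibly disconnected, $H$-surface. It consists of perturbations of the spheres $p_vS$, joined by necks of signed sizes $\tau_e$, with no neck if $\tau_e=0$. At each vertex,
\begin{equation}\label{bal}
\sum_{e\text{ starting at }v}\tau_e\bigl(\xi_{\nu_e}+o(1)\bigr)=0 .
\end{equation}
The perturbations, the $\tau_e$ and the terms $o(1)$ tend to zero with $\max|d_e|$, uniformly in the graph. If $\E>0$, there is at least one neck.
\end{thm}

\begin{proof}
Orient each edge once, and use the chart \eqref{chart} translated by the position of its first vertex. The cylinder $|x|=\rho$ cuts a disc from each of the two spheres. Take $\rho$ so small that the discs on each sphere are disjoint and their complement has a negative first Dirichlet eigenvalue for the second variation. Its second eigenvalue is positive, by (S) and strict domain monotonicity. So the Dirichlet problem on the complement is nondegenerate.

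Let $\varphi_v\in C^{2,1/2}$ displace the circles on $p_vS$ along the outward one of the fields $\pm\partial_z$. The displaced circles bound a nearby outer $H$-surface and nearby $H$-discs. Together these form a piecewise smooth sphere $\hat S_v$. For an edge $e$ from $v$ to $w$, apply Theorem \ref{neck} with $\psi^-=\varphi_v$ and $\psi^+=d_e-\varphi_w$ on the relevant circles. Then
\begin{equation}\label{De}
D_e=d_e+O(\|\varphi_v\|+\|\varphi_w\|).
\end{equation}
If $D_e\neq0$, replace the two discs by the annulus.

Let $\eta$ be the sum of the two outward conormals along the circles of $v$ in the resulting surface. Let $\J_v$ be its inner product with the displacement field, multiplied by the length density. It vanishes exactly when the pieces meet in a $C^1$ way. We write
\[
\J_v=\J_v^0(\varphi_v)+\mathcal R_v ,
\]
where $\J^0_v$ is the same quantity for $\hat S_v$. By Theorem \ref{neck}(b), $\mathcal R_v$ is a $C^1$ function of the data at $v$ and its neighbours. Its derivative is $o(1)$, and $\|\mathcal R_v\|\le C\sum_{e\ni v}|\tau_e|$.

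We have $\J_v^0(0)=0$. The linearization of $\J^0_v$ is, up to positive weights, the sum of the inner and outer Dirichlet-to-Neumann maps of the Jacobi operator. It is symmetric and Fredholm of index zero from $C^{2,1/2}$ to $C^{1,1/2}$. Its kernel $\mathcal K_v$ corresponds to the Jacobi fields of $S$. Thus there is an isomorphism $k_v:\g\to\mathcal K_v$, where $k_v(Y)$ is the displacement having the same normal component as the infinitesimal translation $\dot p_v=Y$ of the sphere. The inverse on the $L^2$ complement of $\mathcal K_v$ is uniformly bounded, since the directions at a vertex range over a compact set.

The contraction principle in the norm $\max_v\|\varphi_v\|$ now gives a unique small solution of
\begin{equation}\label{proj}
\varphi_v\perp\mathcal K_v,\qquad\J_v\in\mathcal K_v .
\end{equation}
It is a $C^1$ function of the configuration, and
\begin{equation}\label{phi}
\|\varphi_v\|\le C\sum_{e\ni v}|\tau_e| .
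\end{equation}
Differentiating \eqref{proj} gives $\|\dot\varphi_v\|\le o(1)\sum_w(\|\dot\varphi_w\|+|\dot p_w|)$, where $w$ runs over $v$ and its neighbours. As the valences are bounded,
\begin{equation}\label{dphi}
\sum_v\|\dot\varphi_v\|^2\le o(1)\sum_v|\dot p_v|^2 .
\end{equation}

Define
\[
\E=\sum_v\bigl(\mathcal A(\hat S_v)-\mathcal A(S)\bigr)+\sum_e\mathcal B_e .
\]
Up to a constant this is the value of $\mathcal A$ on the glued surface. The first sum is $O(\sum\|\varphi_v\|^2)$. By \eqref{phi} and Theorem \ref{neck}(a), $\sum\|\varphi_v\|^2=o(1)\sum\Psi(D_e)$. So $\E$ is comparable to $\sum\Psi(D_e)$. For small arguments $\Psi(d+d')\le C\Psi(d)+Cd'^2$, and \eqref{De} now yields \eqref{comp}.

All pieces are $H$-surfaces, so $\dot\E$ is the integral over the circles of $\eta$ against their velocity. The vector $\eta$ is parallel to the normal of $p_vS$ up to an angle $o(1)$. The velocity is the sum of the translation $\dot p_v$, a vector tangent to the sphere, and terms controlled by $\dot\varphi_v$ and by $\|\varphi_v\|$ times the neighbouring $|\dot p_w|$. With \eqref{dphi} we get
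\[
\dot\E=\sum_v\langle\J_v,k_v(\dot p_v)\rangle_{L^2}+o(1)\Bigl(\sum_v\|\J_v\|^2\Bigr)^{1/2}\Bigl(\sum_v|\dot p_v|^2\Bigr)^{1/2}.
\]
At a critical point choose $k_v(\dot p_v)=\J_v$. For small $\delta$ we conclude that all $\J_v$ vanish. The surface is then smooth by elliptic regularity.

The waists adjacent to $v$ together bound a region, so their fluxes sum to zero. By Theorem \ref{neck}(c), this is \eqref{bal}. If all $\tau_e$ vanish, then so do all $\varphi_v$ and $D_e$, and $\E=0$.
\end{proof}

\section{Existence theorem}

We can now close the ring. Besides the preceding sections we use the Zassenhaus lemma \cite[Theorem 8.16]{Ra}: a Lie group has a neighbourhood of the identity whose intersection with any discrete subgroup lies in a connected nilpotent subgroup.

\begin{thm}[Existence theorem]\label{main}
Let $X$ be a homogeneous three-manifold diffeomorphic to $\R^3$ and let $H>\Ch(X)/2$. Given distinct $H$-spheres $S_1,\dots,S_m$ and $\varepsilon>0$, there is a closed connected $H$-surface $\Sigma$ in $X$ containing compact domains $P_1,\dots,P_m$ with disjoint interiors such that:
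\begin{enumerate}
\item[(i)] $P_i$ is a sphere with at least three holes, and $\pi_1(P_i)\to\pi_1(\Sigma)$ is injective;
\item[(ii)] the image of $P_i$ is within Hausdorff distance $\varepsilon$ of $S_i$.
\end{enumerate}
\end{thm}

\begin{proof}
Distances in $G$ refer to $g_*$. Let $N=\dim\G$ and $S_i=q_iS$. Fix a ball about $1$ containing all the $q_i$. Choose $a_0=1,a_1,\dots,a_l$ such that $a_0,\dots,a_{l-1}$ are $\varepsilon'$-dense in this ball, where $\varepsilon'$ is small.

First we choose an alphabet of elements of $\G$. For a point $o\in G$, let $\alpha_j$ be left translation by $oa_{j-1}^{-1}a_jo^{-1}$, for $1\le j\le l$. Then $\alpha_1\cdots\alpha_j(o)=oa_j$. Take $o$ so far away that $o$ and the sets $o\,c(\mathbb S^2)$ and $\alpha_j^{-1}(o\,c(\mathbb S^2))$ miss the set $Z$ of Theorem \ref{rigid}. Since $\G$ is not nilpotent, there are $\gamma_0,\dots,\gamma_N\in\G$, as close to the identity as we like, with
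\[
[\gamma_0,[\gamma_1,\dots,[\gamma_{N-1},\gamma_N]\dots]]\neq1 .
\]
By the Zassenhaus lemma they generate a nondiscrete group, and so does every nearby tuple. The $\alpha_j$ and $\gamma_j$ are our letters.

Next we build a link for each letter $\lambda$. A nonzero Killing field vanishes on no open set. So we can choose $x_1,\dots,x_N$ close to $o$, and $\nu_1,\dots,\nu_N\in W$, such that
\begin{equation}\label{basis}
K\mapsto\xi_{\nu_i}(K(x_i)),\quad 1\le i\le N,\quad\text{is a basis of }\mathcal M^* .
\end{equation}
Put $x_i'=\lambda^{-1}(x_ic(\nu_i))$. We call the $x_i$ and $x_i'$ ports. They lie outside $Z$, and after a perturbation the ports of all letters are distinct. Each port carries a link covector: $\xi_{\nu_i}$ at $x_i$, and the pullback of $\xi_{-\nu_i}$ by $\lambda$ at $x_i'$. At each port choose a tripod none of whose covectors is parallel to the link covector.

Theorem \ref{rigid} gives a framework $B$ with trivalent vertices approximating these tripods. We keep the names $x_i,x_i'$ for them. By \eqref{dgap}, \eqref{motion} and \eqref{basis}, the $N$ gaps between $x_i$ and $\lambda(x_i')$ are local coordinates for $\lambda\in\G$. If the approximation is close enough, we can therefore adjust each letter slightly so that these gaps vanish. Joining $B$ to $\lambda B$ by these $N$ edges gives a framework $B_\lambda$. It is separated, independent and rigid. It also has two further properties, which are open and invariant under $\G$.
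\begin{enumerate}
\item[(A)] On either copy of $B$, the vectors in $\bigoplus_{v\in B}\g^*$ given by the covectors of its own edges and of the $N$ link edges are independent.
\item[(B)] The four covectors at an endpoint of a link edge are pairwise independent.
\end{enumerate}

By independence and rigidity, the only frameworks near the orbit $\G B_\lambda$ are those on the orbit. The orbit is compact modulo left translations, because $\G$ has compact isotropy. Choose $W_0$ and $\epsilon_0$ suitable for these finitely many orbits, and let $\delta$ be given by Theorem \ref{red}. Choose left invariant open neighbourhoods $U_\lambda$ of the orbits in the spaces of configurations. We take them so small that $\overline U_\lambda$ is compact modulo left translations, is $\delta$-admissible, satisfies (A) and (B), and contains no other frameworks. Then there is $c_0>0$ with
\begin{equation}\label{barrier}
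\sum_e\Psi(d_e)\ge c_0\qquad\text{on every }\partial U_\lambda .
\end{equation}

Now we form the ring. There are reduced words $w$ in the $\gamma_j^{\pm1}$ whose values are nontrivial and tend to $1$. Put $\alpha=\alpha_1\cdots\alpha_l$. As $w^2\neq1$ for $w$ near $1$, one of the words $\alpha w\alpha^{-1}w^{\pm1}$ has a nontrivial value. Write it as $\lambda_1\cdots\lambda_n$, where each $\lambda_j$ is a letter or the inverse of one. It is cyclically reduced, and its value tends to $1$ with $w$.

Take abstract copies $B_j$ of the graph of $B$, for $j\in\mathbb Z/n$. Join $B_{j-1}$ to $B_j$ by the link of $\lambda_j$, reversed for an inverse letter. Cyclic reduction ensures that no port is used twice. Let $U$ be the set of configurations of this ring in which every pair of consecutive copies lies in the corresponding $U_\lambda$. Its closure is admissible, and is compact modulo left translations.

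Place $B_j$ at $\lambda_1\cdots\lambda_jB$ for $0\le j<n$. All gaps vanish except the $N$ gaps of the last link, and these tend to zero as $w\to1$. So this configuration lies in $U$, and by \eqref{comp} its energy tends to zero. On $\partial U$ we have $\E\ge c_0/C$, by \eqref{barrier}. Hence, for $w$ near $1$, the minimum of $\E$ over $\overline U$ is attained in $U$.

This minimum is positive. Otherwise all gaps vanish, so $B_j$ is placed at $\phi_jB$ for some $\phi_j\in\G$. The $\phi_j$ are unique by Theorem \ref{rigid}, and $\phi_j=\phi_{j-1}\lambda_j$. Going around the ring gives $\lambda_1\cdots\lambda_n=1$, a contradiction.

Theorem \ref{red} now gives a closed $H$-surface with a neck. Let $\Sigma$ be a component containing a neck, and replace $\tau_e$ by zero for the necks outside $\Sigma$. Equation \eqref{bal} still holds. Its errors tend to zero as $w\to1$, because all gaps do so by \eqref{comp}.

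Suppose that $\Sigma$ has no neck on the link entering some $B_j$. By (A) and \eqref{bal}, it has none in $B_j$ and none on the link leaving $B_j$. Continuing around the ring, it has no neck at all. Therefore $\Sigma$ has a neck on every link. By (B) and \eqref{bal}, an endpoint $v$ of such a neck carries at least three necks. Cutting along their waists gives a sphere with at least three holes, close to $p_vS$. Each waist has nonzero flux and so bounds no disc in $\Sigma$. Hence this domain satisfies (i).

It remains to locate these domains. As $w\to1$, each pair of consecutive copies approaches its orbit. So $B_0,\dots,B_{l-1}$ are close to the frameworks $\phi\alpha_1\cdots\alpha_jB$, for a single $\phi\in\G$. After a left translation of $\Sigma$ we may assume that $\phi(o)=1$. For each $j<l$ we have then found a domain as above with $p_v$ close to $\phi(oa_j)$. Since $\phi$ is an isometry, these points are $\varepsilon'$-dense in the ball containing the $q_i$. If $\varepsilon'$ and the approximation errors are small enough, we obtain (ii) with distinct vertices for distinct $i$.
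\end{proof}

\section{Consequences for particular geometries}

Call a closed connected $H$-surface \emph{primitive} if its immersion does not factor through a nontrivial covering.

\begin{cor}\label{genus}
Let $X$ be a homogeneous three-manifold diffeomorphic to $\R^3$ and let $H>0$. If $H>\Ch(X)/2$, then $X$ contains primitive closed $H$-surfaces of arbitrarily large genus. Otherwise it contains no closed $H$-surface.
\end{cor}

\begin{proof}
The second statement is known. By \cite{MMPR2}, $X$ is foliated by the translates of an entire Killing graph of constant mean curvature $\Ch(X)/2$, and the maximum principle applies.

For the first, apply Theorem \ref{main} to $m$ disjoint spheres, with $\varepsilon$ so small that the $P_i$ have disjoint images. Suppose that the immersion factors through a covering $\pi:\Sigma\to\Sigma'$. The surface $\Sigma'$ is orientable because $H\ne0$. The sets $\pi(P_i)$ are disjoint, and each carries a nonabelian subgroup of $\pi_1(\Sigma')$. Enlarge them to disjoint connected subsurfaces and fill in the complementary discs. This gives $m$ disjoint incompressible subsurfaces of negative Euler characteristic. So $\Sigma'$ has genus at least $1+m/2$. A quotient $\Sigma'$ of least genus is primitive.
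\end{proof}

For a semidirect product $\R^2\rtimes_A\R$ with its canonical metric and $\operatorname{tr}A\ge0$, one has $\Ch=\operatorname{tr}A$; see \cite{MMPR2}. This gives the following explicit form.

\begin{cor}
The space $\R^2\rtimes_A\R$ contains primitive closed $H$-surfaces of arbitrarily large genus if and only if $2H>\operatorname{tr}A$. In particular, they exist for every $H>0$ and every left invariant metric on $\mathrm{Sol}_3$ or $\widetilde{\mathrm E}(2)$.
\end{cor}

In the standard $\mathrm{Sol}_3$ one cannot ask for embedded examples. Rosenberg showed by Alexandrov reflection that closed embedded $H$-surfaces there are spheres; see \cite[Section 5]{FM}.

\end{document}
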